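\documentclass[a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,noend]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Oish}{\widetilde{O}}
\newcommand{\Omegaish}{\widetilde{\Omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Greedy Shortcut Sets Below the Cube-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A natural way to build a shortcut set with hopbound $\beta$ is to keep adding the edge that most reduces the total distance between pairs that are still more than $\beta$ apart. Bals, Blikstad, Bodwin, Dadush, Forster, and Nazari (2025) proved that on DAGs this greedy algorithm ties the Kogan--Parter size bound $\Oish((n/\beta)^{3/2}+n^2/\beta^3)$. We prove that the same algorithm, unmodified, does polynomially better:
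\begin{itemize}
\item On every $n$-node directed graph, with no preprocessing, it adds $\Oish((n/\beta)^{\sqrt2}+n^2/\beta^{2+\sqrt2})$ edges. In particular, $n$ edges suffice for hopbound $\Oish(n^{1-1/\sqrt2})$, where $1-1/\sqrt2<0.2929$.
\item It adapts to sparse transitive closures. If there are $T$ reachable pairs, then $n$ edges suffice for hopbound $\Oish((T/n)^{1-1/\sqrt2})$.
\end{itemize}
The analysis is spectral. It combines a trace inequality of fractional order with a method for converting long detours into single edges that the greedy algorithm can find.
\end{abstract}

\section{Introduction}

This paper is about \emph{shortcut sets}, which lower the diameter of a directed graph without changing its reachability relation. They underlie much of the work on parallel reachability \cite{UY91,Fin18,JLS19}.

Throughout, $G$ is an unweighted directed graph on $n$ nodes. We write $u\leadsto v$, and call $(u,v)$ a \emph{reachable pair}, if $G$ has a path from $u$ to $v$. This includes the case $u=v$.

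\begin{definition}[Shortcut Sets]
A \textbf{shortcut set} for $G$ is a set $H$ of edges $(u,v)$ with $u\leadsto v$. It has \textbf{hopbound} $\beta$ if $\dist_{G\cup H}(s,t)\le\beta$ whenever $s\leadsto t$.
\end{definition}

The extremal question is how large $H$ must be, given $n$ and $\beta\ge1$. The best published upper bound, apart from logarithmic factors, is that of Kogan and Parter \cite{KP22}. Lower bounds were developed in \cite{Hes03,HP18,BH23,VXX24}. Table~\ref{tbl:prior} compares these results with ours. The notation $\Oish$ hides factors polylogarithmic in $n$, and logarithms of $n$ are to base two.

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
\textbf{Size for hopbound $\beta$} & \textbf{Hopbound for size $n$} & \textbf{Citation}\\
\midrule
$\Oish(n^2/\beta^2)$ & $\Oish(n^{1/2})$ & \cite{UY91,BRR10}\\
$\Oish((n/\beta)^{3/2}+n^2/\beta^3)$ & $\Oish(n^{1/3})$ & \cite{KP22}; for greedy, \cite{BBB25}\\
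$\Oish((n/\beta)^{\sqrt2}+n^2/\beta^{2+\sqrt2})$ & $\Oish(n^{1-1/\sqrt2})$ & Theorem~\ref{thm:main}, for greedy\\
\midrule
$\Omegaish((n/\beta)^{4/3})$ when $\beta\ge n^{1/4}$ & $\Omega(n^{1/4})$ & \cite{BH23,VXX24}\\
\bottomrule
\end{tabular}
\caption{Upper and lower bounds for shortcut sets in directed graphs.}
\label{tbl:prior}
\end{table}

\subsection{Shortcut Sets and the Greedy Algorithm}

Algorithm~\ref{alg:greedy} was formulated by Bals, Blikstad, Bodwin, Dadush, Forster, and Nazari \cite{BBB25}, following Berman, Raskhodnikova, and Ruan \cite{BRR10}. It is deterministic and runs in polynomial time.

\begin{algorithm}[h]
\DontPrintSemicolon
\KwIn{a directed graph $G$ and a hopbound $\beta\ge1$}
$H\gets\emptyset$\;
\While{some reachable pair has distance $>\beta$ in $G\cup H$}{
add to $H$ an edge $(u,v)$ with $u\leadsto v$ that most decreases
\[
\phi(H):=\sum_{s\leadsto t,\ \dist_{G\cup H}(s,t)>\beta}\dist_{G\cup H}(s,t)
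\]
}
\Return{$H$}
\caption{The greedy algorithm of \cite{BBB25}}
\label{alg:greedy}
\end{algorithm}

The main theorem of \cite{BBB25} is that Algorithm~\ref{alg:greedy} attains the Kogan--Parter bound on DAGs. Graphs with cycles are handled there by a separate preprocessing phase. That paper leaves open whether a better analysis of the algorithm is possible.

The difficulty is that the algorithm looks only one edge ahead. A long detour around a shortest path can become useful once several of its parts are shortcut, even though shortcutting any one part gains nothing. So an existence proof for small shortcut sets does not by itself bound the output of the greedy algorithm.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
On any $n$-node directed graph, Algorithm~\ref{alg:greedy} returns a shortcut set with hopbound $\beta$ and size
\[
|H|\le\Oish\left(\frac{n^{\sqrt2}}{\beta^{\sqrt2}}+\frac{n^2}{\beta^{2+\sqrt2}}\right).
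\]
\end{theorem}

This improves on \cite{KP22,BBB25} by a polynomial factor whenever $n^{\Omega(1)}\le\beta\le n^{1-\Omega(1)}$. It also shows that the preprocessing phase is unnecessary. Theorem~\ref{thm:main} is the worst case of a bound that depends on the size of the transitive closure.

\begin{theorem}\label{thm:closure}
Let $G$ be an $n$-node directed graph with $T$ reachable pairs, and put $X:=T/\beta^{2+\sqrt2}$. Then Algorithm~\ref{alg:greedy} returns a shortcut set with hopbound $\beta$ and size
\[
|H|\le\Oish\left(X+n^{2-\sqrt2}X^{\sqrt2-1}\right).
\]
In particular, for every budget $m\ge n$ there is a $\beta=\Oish(1+(T/m)^{1-1/\sqrt2})$ for which it adds at most $m$ edges.
\end{theorem}

Thus, at linear size, $n$ can be replaced in the hopbound by the average number of nodes that a node reaches. Both theorems are proved in Section~\ref{sec:greedy}. They use a trace inequality that is introduced in Section~\ref{sec:warmup} and proved in Section~\ref{sec:trace}.

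We do not reach the lower bound $n^{1/4}$, and we do not decide whether Algorithm~\ref{alg:greedy} is existentially optimal. Remark~\ref{rem:limit} identifies the step at which our exponent stops.

\subsection{Other Related Work}

Our use of the potential $\phi$ follows \cite{BRR10,BBB25}. The rerouting in Lemma~\ref{lem:reroute}, which takes one new edge and then a short piece of another path, also drives the analyses in \cite{KP22,BBB25}. The detours that our traces count correspond to the \emph{bridges} of Bodwin, Hoppenworth, and Trabelsi \cite{BHT23}.

On the analytic side, we rely on the tracial joint spectral measure of Hein\"avaara \cite{Hei25}. Proving a sharp inequality by finding a subharmonic minorant is the method of Pichorides \cite{Pic72}. Long \cite{Lon26} recently combined Hein\"avaara's measure with a log-determinant comparison to obtain sharp bounds for Volterra operators. Lemma~\ref{lem:compare} is a form of that comparison, and we include a proof.

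Other recent work on shortcut sets concerns running time \cite{BDH26}, communication \cite{BS26}, and certified constructions \cite{HRZ26}. Bernstein and Wein \cite{BW23} extended the Kogan--Parter bound to approximate hopsets. Our argument does not control stretch.

\section{Warmup: Counting Detours with Traces}\label{sec:warmup}

For a matrix $A$, let $\|A\|_q$ be the $\ell_q$ norm of its singular values. Thus $\|A\|_2$ is the Frobenius norm and $\|A\|_\infty$ is the operator norm. For real matrices let $\ip{A}{B}=\tr(A^\top B)=\sum_{u,v}A(u,v)B(u,v)$. We use three standard facts \cite{Bha97}:
\begin{itemize}
\item these norms satisfy H\"older's inequality;
\item they do not increase when off-diagonal blocks are set to zero;
\item the eigenvalues of $A$ satisfy Weyl's inequality $\sum_i|\lambda_i|^q\le\|A\|_q^q$.
\end{itemize}

Here is the idea of the proof, informally. Take a family of shortest paths of length about $\beta$ in a DAG. Let $N(u,v)$ be the number of paths on which $u$ precedes $v$, divided by the largest number of paths through a node. Then $N$ is nilpotent, and $I+N+N^\top\succeq0$ because it dominates a Gram matrix. If the paths are evenly spread, $N$ has a singular value of order $\beta$. Since $|x|^3\le x^3+2x^2$ for $x\ge-1$, summing over the eigenvalues of $N+N^\top$ gives
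\[
\|N+N^\top\|_3^3\le6\ip{N}{N^2}+4\|N\|_2^2 .
\]
The last term counts overlaps between paths. The term $\ip{N}{N^2}$ counts detours that leave a path and rejoin it after following two other paths. If no edge removes a $1/n$ fraction of the potential, one expects both terms to be $\Oish(n)$. This gives $\beta^3\le\Oish(n)$, the Kogan--Parter bound.

To gain a power of $\beta$, we replace $N^2$ by a matrix that behaves like $N^{a-1}$ for some $a>3$.

\begin{theorem}[Trace Inequality]\label{thm:trace}
Let $0<\delta\le1/4$ and $a=2+\sqrt2-\delta$, and define
\[
F(z):=\int_1^\infty\left(\frac{z}{t+z}\right)^4t^{a-2}\,dt\qquad(\re z>-1).
\]
Let $N$ be a real square matrix with eigenvalues $\lambda_i$ and with $I+N+N^\top\succeq0$. Then
\[
\delta\|N\|_a^a\le O\Big(|\ip{N}{F(N)}|+\delta^{-1}\|N\|_2^2+\sum_i|\lambda_i|^a\Big),
\]
where the implied constant is absolute.
\end{theorem}

Now $\ip{N}{F(N)}$ is a signed count of detours with any number of segments. These detours may be much longer than the stretch of path that they bypass. The main work of the next section is to bound this count using single edges only.

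\section{Simple Greedy Beats the Kogan--Parter Tradeoff}\label{sec:greedy}

\subsection{Potential Reduction Lemma and Proof of Theorems~\ref{thm:main} and~\ref{thm:closure}}

Fix a round of the algorithm. Call a pair \emph{active} if it contributes to $\phi=\phi(H)$. Let $\Delta$ be the largest decrease in $\phi$ that one edge can achieve, and put
\[
h:=\phi/\Delta .
\]
Joining the most distant active pair removes at least $\phi/T$ from the potential, so $1\le h\le T$.

\begin{lemma}[Potential Reduction Lemma]\label{lem:potential}
In every round, $h\cdot\min\{1,h/n\}^{\sqrt2}\le\Oish(X)$.
\end{lemma}

If $h\ge n$, the lemma gives $h\le\Oish(X)$. Otherwise it gives $h^{1+\sqrt2}\le\Oish(n^{\sqrt2}X)$, that is, $h\le\Oish(n^{2-\sqrt2}X^{\sqrt2-1})$. Each round multiplies $\phi$ by $1-1/h$, and $\phi$ is an integer that starts below $n^3$. So the number of rounds is at most $O(\log n)$ times the largest value of $h$.

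This proves the size bound in Theorem~\ref{thm:closure}. Its last sentence follows by choosing $\beta$ so that $X\le m/(2\log n)^C$ for a large constant $C$. Substituting $T\le n^2$ gives Theorem~\ref{thm:main}.

\subsection{Proof of Lemma~\ref{lem:potential}}

Since an active pair exists, $\beta<n$. If $n$ is bounded or $\beta<\log^2n$, the lemma follows from $h\le T$. So assume that $n$ is large and $\beta\ge\log^2n$, and set
\[
\delta:=1/\log n,\qquad a:=2+\sqrt2-\delta,\qquad\eta:=\log^{-24}n .
\]
All distances below are in $G\cup H$. We encode the paths of the active pairs by matrices, and then bound the $a$-norm of these matrices from above and from below.

\paragraph{Pieces, windows, and blocks.}
Let $L=2^\ell$ satisfy $\beta/4<L\le\beta/2$. For each active pair, fix a shortest path and discard every second node. Cut the remaining sequence into as many disjoint \emph{pieces} of $L$ consecutive entries as possible. The total number $p$ of pieces, counted with multiplicity, satisfies
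\[
\phi/4\le pL\le\phi .
\]
Number the positions in each piece $0,\dots,L-1$. The nodes in positions $i<i'$ are at distance exactly $2(i'-i)$. For $0\le j\le\ell$, cut each piece into \emph{level-$j$ windows} of $2^j$ consecutive positions.

The \emph{level} of a pair of positions $i<i'$ in a piece is the largest $j$ with $\lfloor i'/2^j\rfloor-\lfloor i/2^j\rfloor\ge3$, or $0$ if there is no such $j$. The pairs of level $j$ form a disjoint union of products $W\times W'$ of level-$j$ windows. We call these $(W,W')$ the \emph{level-$j$ blocks}. By the maximality of $j$, the window $W'$ comes at most five windows after $W$. So each window is the first member of at most five blocks of its level, and the second member of at most five.

The following lemma is the only place in the remaining argument where we use the definition of $\Delta$.

\begin{lemma}[Rerouting]\label{lem:reroute}
Let $u\leadsto x$. There are at most $5\Delta/2^j$ level-$j$ blocks $(W,W')$ such that $u\in W$ and $\dist(x,v)\le2^{j+1}-2$ for some $v\in W'$.
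\end{lemma}
\begin{proof}
Take such a block and such a node $v$. We have $\dist(u,v)\ge2$ if $j=0$, and $\dist(u,v)>2^{j+2}$ if $j\ge1$. In both cases $\dist(u,v)\ge3\cdot2^j-1$, and in particular $x\ne u$. Adding the edge $(u,x)$ lowers this distance to at most $2^{j+1}-1$. So the contribution to $\phi$ of the active pair that owns the block drops by at least $2^j$. The path of an active pair visits $u$ at most once, so the pair owns at most five of the blocks being counted. The total drop is at most $\Delta$.
\end{proof}

\paragraph{The matrices.}
Let $\deg(v)\le n^2$ be the number of pieces containing $v$. By the pigeonhole principle, there is a power of two $d$ such that $U:=\{v:d/2<\deg(v)\le d\}$ satisfies
\[
M:=\sum_{v\in U}\deg(v)\ge\Omega(\phi/\log n).
\]
Write $n':=|U|$, so that $n'd/2<M\le n'd$. Define
\[
\kappa:=\eta\min\{1,h/n'\},\qquad w:=\kappa/d,\qquad\rho:=w\Delta .
\]
Since $\Delta=\phi/h$ and $\phi\le O(n'd\log n)$, we have
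\begin{equation}\label{eq:rho}
\rho\le O(\kappa n'\log n/h)\le O(\eta\log n).
\end{equation}

For a window $W$, let $\psi_W\in\mathbb R^U$ be $\sqrt w$ times the indicator vector of its nodes in $U$. Let $\Psi_j$ be the matrix with one column $\psi_W$ for each level-$j$ window. For $u,v\in U$, let $N_j(u,v)$ be $w$ times the number of level-$j$ windows in which $u$ strictly precedes $v$. Then
\begin{equation}\label{eq:gram}
\Psi_j\Psi_j^\top=D+N_j+N_j^\top,\qquad0\preceq D\preceq\kappa I\preceq I,
\end{equation}
where $D$ is diagonal with entries $w\deg(v)$.

Call a real $U\times U$ matrix $Z$ \emph{forward} if $Z(u,v)=0$ unless $u\leadsto v$. The identity and all $N_j$ are forward. Linear combinations and products of forward matrices are forward. By the Cayley--Hamilton theorem, so are their inverses.

Choose $J$ to maximize $\|N_J\|_a$, and put
\[
N:=N_J,\qquad B:=\|N_\ell\|_2^2,\qquad Q:=B+\|N\|_a^a .
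\]
Entrywise $0\le N_j\le N_\ell$. Hence $\|N_j\|_2^2\le B$, and $\|N_j\|_3^3\le\|N_j\|_2^2+\|N_j\|_a^a\le Q$, for every $j$.

\begin{lemma}\label{lem:frob}
$B\le\Oish(\kappa^2n'^2/h)$.
\end{lemma}
\begin{proof}
The matrix $N_\ell$ is the sum of $\psi_W\psi_{W'}^\top$ over all blocks. Consider the part of this sum that comes from level $j$. By Lemma~\ref{lem:reroute} with $x=v$, each entry is at most $5\rho/2^j$. The entries sum to at most $5\cdot2^jwM\le5\cdot2^j\kappa n'$. So this part has squared Frobenius norm at most $25\rho\kappa n'$. Now use the triangle inequality over the $O(\log n)$ levels, and \eqref{eq:rho}.
\end{proof}

\begin{lemma}\label{lem:resolvent}
For $\tau\ge\kappa$, the matrix $P=(\tau I+N_j^\top)^{-1}$ exists, and
\[
\|P\|_\infty\le2/\tau,\qquad\|\Psi_j^\top P\|_\infty\le1/\sqrt\tau .
\]
\end{lemma}
\begin{proof}
Let $x=(\tau I+N_j^\top)y$. By \eqref{eq:gram},
\[
2\|x\|\|y\|\ge2y^\top x\ge\tau\|y\|^2+\|\Psi_j^\top y\|^2 .
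\]
Thus $\|y\|\le2\|x\|/\tau$, and $\|\Psi_j^\top y\|^2\le2\|x\|\|y\|-\tau\|y\|^2\le\|x\|^2/\tau$.
\end{proof}

\paragraph{From long detours to single edges.}
The next lemma is the key step. It says that $N$ correlates poorly with any forward matrix of small trace norm, however long the routes that this matrix represents. For comparison, H\"older's inequality alone would give the bound $rt$.

The proof inserts a factor of the identity that appends one \emph{short} segment to each detour, up to a small error. A single edge can then replace everything before that segment.

\begin{lemma}[Decorrelation]\label{lem:decor}
There is an $\eps=O(\log^{-2}n)$ with the following property. Let $t\ge1$ and $r:=Qt^{-a}$. If $Z$ is forward, $\|Z\|_\infty\le1$ and $\|Z\|_1\le r$, then
\[
|\ip{N}{Z}|\le\eps\,r\,t^{11/12}.
\]
\end{lemma}
\begin{proof}
Write $N=\sum_jC_j$, where $C_j$ is the sum of $\psi_W\psi_{W'}^\top$ over the level-$j$ blocks that lie inside one level-$J$ window. Fix $j$, and put
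\[
\tau:=\eta^{1/3}t^{(a-1)/3}\ge\kappa,\qquad P:=(\tau I+N_j^\top)^{-1},\qquad Y:=C_jN_j^\top .
\]
Since $I=N_j^\top P+\tau P$, we have
\begin{equation}\label{eq:split}
\ip{C_j}{Z}=\ip{Y}{ZP^\top}+\tau\ip{C_jP}{Z}.
\end{equation}

\emph{The first term.} The matrix $ZP^\top=Z(\tau I+N_j)^{-1}$ is forward, so only the entries $Y(u,x)$ with $u\leadsto x$ matter. Summing over the blocks of $C_j$,
\[
Y(u,x)=\sum_{(W,W')}\psi_W(u)\cdot(N_j\psi_{W'})(x).
\]
If a summand is nonzero, then $u\in W$, and $x$ precedes some $v\in W'$ in some level-$j$ window. This implies $\dist(x,v)\le2^{j+1}-2$. By Lemma~\ref{lem:reroute}, at most $5\Delta/2^j$ summands are nonzero when $u\leadsto x$. Cauchy--Schwarz and $\|\psi_W\|^2\le w2^j$ now give
\[
\sum_{u\leadsto x}Y(u,x)^2\le\frac{5\Delta}{2^j}\sum_{(W,W')}\|\psi_W\|^2\|N_j\psi_{W'}\|^2\le25\rho\,\|N_j\Psi_j\|_2^2 .
\]
By \eqref{eq:gram} and H\"older's inequality, $\|N_j\Psi_j\|_2^2\le\|N_j\|_2^2+2\|N_j\|_3^3\le3Q=3rt^a$. Also $\|Z\|_2\le\sqrt r$, so Lemma~\ref{lem:resolvent} gives $\|ZP^\top\|_2\le2\sqrt r/\tau$. Using \eqref{eq:rho},
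\[
|\ip{Y}{ZP^\top}|\le O\big(\sqrt\rho\;r\,t^{a/2}/\tau\big)\le O\big(\eta^{1/6}\sqrt{\log n}\;r\,t^{(a+2)/6}\big).
\]

\emph{The second term.} We can write $C_j=\Psi_jK\Psi_j^\top$, where $K$ is a $0/1$ matrix with at most five ones in each row and column. Thus $\|K\|_\infty\le5$, and $\|\tau K\Psi_j^\top P\|_\infty\le5\sqrt\tau$ by Lemma~\ref{lem:resolvent}. Let $Z=\sum_i\sigma_ix_iy_i^\top$ be a singular value decomposition. Then
\[
\tau|\ip{C_jP}{Z}|\le5\sqrt\tau\sum_i\sigma_i\|\Psi_j^\top x_i\|\le5\Big(\tau r\sum_i\sigma_i\|\Psi_j^\top x_i\|^2\Big)^{1/2}.
\]
We have $\sigma_i\le1$, $\sum_i\sigma_i\le r$, and $\|N_j\|_a\le Q^{1/a}=tr^{1/a}$. So \eqref{eq:gram} and H\"older's inequality give
\[
\sum_i\sigma_i\|\Psi_j^\top x_i\|^2\le r+2\Big\langle N_j,\sum_i\sigma_ix_ix_i^\top\Big\rangle\le r+2\|N_j\|_a\,r^{1-1/a}\le3rt .
\]
The second term of \eqref{eq:split} is therefore $O(r\sqrt{\tau t})=O(\eta^{1/6}\,r\,t^{(a+2)/6})$.

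To finish, sum over the $O(\log n)$ levels, and note that $\eta^{1/6}=\log^{-4}n$ and $(a+2)/6<11/12$.
\end{proof}

\paragraph{The upper bound.}
We apply Lemma~\ref{lem:decor} twice, once for detours and once for cycles.

\begin{lemma}\label{lem:upper}
$Q\le O(B\log^2n)$.
\end{lemma}
\begin{proof}
By \eqref{eq:gram}, Theorem~\ref{thm:trace} applies to $N$. We bound the first and last terms on its right side.

\emph{Detours.} For $t\ge1$, let $A_t:=N(tI+N)^{-1}=I-t(tI+N)^{-1}$. This matrix is forward. Lemma~\ref{lem:resolvent} gives $\|A_t\|_\infty\le3$ and $\|A_t\|_a\le2Q^{1/a}/t$. Hence
\[
\|A_t^4\|_\infty\le81,\qquad\|A_t^4\|_1\le\|A_t\|_4^4\le3^{4-a}\|A_t\|_a^a\le81\,Qt^{-a}.
\]
Applying Lemma~\ref{lem:decor} to $A_t^4/81$, we get
\[
|\ip{N}{F(N)}|\le\int_1^\infty|\ip{N}{A_t^4}|\,t^{a-2}\,dt\le81\,\eps Q\int_1^\infty t^{-13/12}\,dt=O(\eps Q).
\]

\emph{Cycles.} Obtain $N^\circ$ from $N$ by keeping only the entries $(u,v)$ with $u$ and $v$ in the same strongly connected component of $G$. In a topological order of the components, $N$ is block triangular and $N^\circ$ is its block diagonal part. So the two matrices have the same eigenvalues, and $\|N^\circ\|_q\le\|N\|_q$ for $q\ge1$.

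For $t\ge1$, let $k(t)\le Qt^{-a}$ be the number of singular values of $N^\circ$ that are at least $t$. Take a singular value decomposition of each diagonal block, and let $Z$ be the sum of $x_iy_i^\top$ over these $k(t)$ singular values. Then $Z$ is block diagonal, and hence forward. It satisfies $\|Z\|_\infty\le1$, $\|Z\|_1=k(t)$, and $\ip{N}{Z}=\ip{N^\circ}{Z}\ge t\,k(t)$. Lemma~\ref{lem:decor} therefore gives $k(t)\le\eps Qt^{-a-1/12}$. The singular values below $1$ contribute at most $B$ to $\|N^\circ\|_a^a$. By Weyl's inequality,
\[
\sum_i|\lambda_i|^a\le\|N^\circ\|_a^a\le B+k(1)+\int_1^\infty at^{a-1}k(t)\,dt\le B+O(\eps Q).
\]

Theorem~\ref{thm:trace} now gives $\delta(Q-B)\le O(\eps Q+B/\delta)$. Since $\eps=O(\delta^2)$ and $n$ is large, the term $O(\eps Q)$ is at most $\delta Q/2$. Hence $Q\le O(B/\delta^2)$.
\end{proof}

\paragraph{The lower bound.}
The length of the pieces and the size of the transitive closure enter here.

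\begin{lemma}\label{lem:lower}
$Q\ge\Omegaish\big((\kappa\beta)^a\,n'^2/T\big)$.
\end{lemma}
\begin{proof}
On average, a piece has $\bar k:=M/p\ge\Omega(L/\log n)$ nodes in $U$. Our assumptions on $\beta$ and $n$ give $\bar k\ge4$.

For $v\in U$ and a piece containing $v$, count the nodes of $U$ before $v$ and after $v$ in the piece, and take the smaller number. Let $b(v)$ be $w$ times the sum of these numbers over the pieces containing $v$. A piece with $k$ nodes in $U$ contributes at least $wk(k-2)/4$ to $\sum_vb(v)$. By convexity,
\[
\sum_vb(v)\ge wp\,\bar k(\bar k-2)/4\ge wM\bar k/8\ge\kappa n'\bar k/16 .
\]
Row $v$ and column $v$ of $N_\ell$ each sum to at least $b(v)$. So the entries of $N_\ell^2$ sum to at least $\sum_vb(v)^2\ge n'(\kappa\bar k/16)^2$. Since $N_\ell^2$ is forward, it has at most $T$ nonzero entries. Thus
\[
\|N_\ell\|_4^4\ge\|N_\ell^2\|_2^2\ge n'^2(\kappa\bar k/16)^4/T .
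\]
Every row and column of $N_\ell$ sums to at most $wdL=\kappa L$, so $\|N_\ell\|_\infty\le\kappa L$. The lemma follows from $Q\ge\|N_\ell\|_a^a\ge(\kappa L)^{a-4}\|N_\ell\|_4^4$ and $L>\beta/4$.
\end{proof}

Lemmas~\ref{lem:frob}, \ref{lem:upper} and~\ref{lem:lower} together give $(\kappa\beta)^an'^2/T\le\Oish(\kappa^2n'^2/h)$, that is,
\[
h\kappa^{a-2}\le\Oish(T/\beta^a).
\]
On the left, $\kappa^{a-2}\ge\kappa^{\sqrt2}\ge(\eta\min\{1,h/n\})^{\sqrt2}$. On the right, $T/\beta^a=\beta^\delta X\le2X$. This proves Lemma~\ref{lem:potential}.

\section{Combining Spectral Measures and Subharmonic Functions to Prove the Trace Inequality}\label{sec:trace}

This section proves Theorem~\ref{thm:trace}. We reduce it to an inequality for complex numbers. Throughout, $N$, $a$, $\delta$ and $F$ are as in that theorem, and all implied constants are absolute. For a complex matrix $A$ we write $\re A=(A+A^*)/2$.

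\subsection{Background on Tracial Joint Spectral Measures}

\begin{theorem}[Hein\"avaara \cite{Hei25}]\label{thm:hei}
For Hermitian matrices $A_1,A_2$ of the same size, there is a positive measure $\mu$ on $\mathbb R^2\setminus\{0\}$ with the following property. Let $f:\mathbb R\to\mathbb R$ be measurable, with $f(0)=0$ and with $f(x)/x$ integrable on every bounded interval. Then for all real $c_1,c_2$,
\[
\int f(c_1x_1+c_2x_2)\,d\mu(x_1,x_2)=\int_0^1\tr f\big(s(c_1A_1+c_2A_2)\big)\,\frac{1-s}{s}\,ds .
\]
\end{theorem}

Write $N=A_1+iA_2$ with $A_1,A_2$ Hermitian, and identify $\mathbb R^2$ with $\mathbb C$. The identity becomes
\begin{equation}\label{eq:hei}
\int f(\re(cz))\,d\mu(z)=\int_0^1\tr f\big(s\re(cN)\big)\,\frac{1-s}{s}\,ds\qquad(c\in\mathbb C).
\end{equation}

\begin{lemma}\label{lem:mu}
The measure $\mu$ has the following properties.
\begin{enumerate}
\item[(1)] Its support is bounded and lies in $\{\re z\ge-1/2\}$.
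\item[(2)] $\int|z|^q\,d\mu$ is finite for $q>0$, and is $\Theta(\|N\|_q^q)$ for $2\le q\le4$.
\item[(3)] $\tr N^k=k(k+1)\int z^k\,d\mu$ for all integers $k\ge1$.
\item[(4)] $\ip{N}{F(N)}=\int\bar z\,(z^2F(z))''\,d\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply \eqref{eq:hei} with $c\in\{1,i\}$ to the indicator of $\{|x|>\|N\|_\infty\}$. Then apply it with $c=1$ to the indicator of $\{x<-1/2\}$. The right side vanishes in each case. For (2), take $f(x)=|x|^q$ and $c\in\{1,i\}$, and use $\int_0^1s^{q-1}(1-s)\,ds=1/(q(q+1))$.

Taking $f(x)=x^k$ gives $\tr(cN+\bar cN^*)^k=k(k+1)\int(cz+\bar c\bar z)^k\,d\mu$ for all $c$. The coefficient of $c^k$ gives (3). The coefficient of $c^{k-1}\bar c$ gives
\[
\tr(N^*N^{k-1})=k(k+1)\int\bar zz^{k-1}\,d\mu=\int\bar z\,(z^{k+1})''\,d\mu .
\]
So (4) holds with any polynomial in place of $F$. By Runge's theorem, $F$ is a locally uniform limit of polynomials on $\{\re z>-1\}$. This half-plane contains the spectrum of $N$ and the support of $\mu$. Since $\int|z|\,d\mu<\infty$, we may pass to the limit.
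\end{proof}

The next lemma compares $\mu$ with the eigenvalues of $N$ (compare \cite{Lon26}).

\begin{lemma}\label{lem:compare}
Let $\Phi$ be continuous and subharmonic on $\mathbb C$, with $\Phi(sz)=s^a\Phi(z)$ for $s\ge0$. Then
\[
\int\Phi\,d\mu\ge\frac1{a(a+1)}\sum_i\Phi(\lambda_i).
\]
\end{lemma}
\begin{proof}
Define a measure $\mu_0$ on $\mathbb C\setminus\{0\}$ by $\int g\,d\mu_0=\sum_{\lambda_i\ne0}\int_0^1g(s\lambda_i)\frac{1-s}{s}\,ds$. The right side of the lemma equals $\int\Phi\,d\mu_0$. We first show that for every $\zeta\ne0$,
\begin{equation}\label{eq:log}
\int\ln|1-z/\zeta|\,d\mu(z)\ge\int\ln|1-z/\zeta|\,d\mu_0(z).
\end{equation}
Apply \eqref{eq:hei} with $f(x)=\ln|1-x|$ and $c=e^{i\theta}/(\zeta\cos\theta)$, and average over $\theta\in[0,2\pi]$. The value of $f$ at $1$ is irrelevant, as \eqref{eq:hei} shows when applied to the indicator of $\{1\}$. The integrals may be exchanged because their positive parts are integrable: $f(x)\le|x|^{1/2}$, and $|\cos\theta|^{-1/2}$ is integrable.

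On the left, $1-\re(cz)=\re(e^{i\theta}(1-z/\zeta))/\cos\theta$. So the average of $f(\re(cz))$ is $\ln|1-z/\zeta|$. On the right, put $A=I-sN/\zeta$. Then
\[
\tr f(s\re(cN))=\ln\left|\det\frac{A+e^{-2i\theta}A^*}{2\cos\theta}\right| .
\]
The average of $\ln|2\cos\theta|$ is zero, and $\omega\mapsto\ln|\det(A+\omega A^*)|$ satisfies the sub-mean value inequality. So the average of this expression is at least $\ln|\det A|=\sum_i\ln|1-s\lambda_i/\zeta|$. This proves \eqref{eq:log}.

Let $\nu\ge0$ be the Riesz measure of $\Phi$. By homogeneity, $\nu(\{|\zeta|\le r\})$ is proportional to $r^a$, so $1/|\zeta|$ is locally $\nu$-integrable. Take an open disc $\mathbb D$ centered at $0$ that contains the closed supports of $\mu$ and $\mu_0$. The Riesz decomposition theorem \cite{Ran95} gives
\[
\Phi(z)=\int_{\mathbb D}\ln|1-z/\zeta|\,d\nu(\zeta)+\re g(z)\qquad(z\in\mathbb D),
\]
where $g$ is holomorphic and $g(0)=0$. Expanding $g$ in a power series and using Lemma~\ref{lem:mu}(3), we get $\int g\,d\mu=\int g\,d\mu_0$. It remains to integrate \eqref{eq:log} against $\nu$ over $\mathbb D$. Here the exchange of integrals is justified by $\ln|1-z/\zeta|\le|z|/|\zeta|$.
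\end{proof}

\subsection{Main Proof}

For large $z=re^{i\theta}$, the real part of the integrand in Lemma~\ref{lem:mu}(4) is close to a multiple of $r^au(\theta)$, where
\[
u(\theta):=\cos((a-2)\theta).
\]
This is negative near the imaginary axis. We correct the sign by subtracting a subharmonic function. The constant $2+\sqrt2$ arises in this step.

\begin{lemma}\label{lem:minorant}
There is a Lipschitz function $q$ on $[0,\pi]$, with $|q|,|q'|\le O(1)$, such that
\begin{enumerate}
\item[(1)] $u(\theta)-q(\theta)\ge\Omega(\delta)$ for $0\le\theta\le\pi/2$, and
\item[(2)] the function $\Phi(re^{i\theta}):=r^aq(|\theta|)$, for $|\theta|\le\pi$, is subharmonic on $\mathbb C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\theta_0=\pi/2-\pi/a$ and $\theta_1=\pi/(2(a-2))$. For $0\le\delta\le1/4$ we have $\theta_0\in[0.57,0.66]$, $\theta_1\in[1.11,1.35]$, and $\pi/a>0.92$. The function $u$ is positive on $[0,\theta_1)$ and nonpositive on $[\theta_1,\pi/2]$. Let
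\[
q_0(\theta):=u(\theta_0)\cos(a(\theta-\theta_0))+\frac{u'(\theta_0)}a\sin(a(\theta-\theta_0)),\qquad g:=u-q_0 .
\]
Then $g(\theta_0)=g'(\theta_0)=0$ and $g''+a^2g=4(a-1)u$, so
\[
g(\theta)=\frac{4(a-1)}a\int_{\theta_0}^\theta\sin(a(\theta-s))\,u(s)\,ds .
\]
It follows that $g>0$ on $[0,\theta_1]\setminus\{\theta_0\}$, even when $\delta=0$. By compactness, $g\ge\Omega(1)$ at all $\theta\in[0,\theta_1]$ with $|\theta-\theta_0|\ge1/4$. This includes $\theta_1$.

At the right endpoint,
\[
g(\pi/2)=u(\theta_0)+u(\pi/2)=\cos\Big(\frac\pi2\cdot\frac{(a-2)^2}a\Big)-\cos\Big(\frac\pi2(4-a)\Big).
\]
Both angles lie in $[\pi/6,\pi/2]$, and
\begin{equation}\label{eq:threshold}
(4-a)-\frac{(a-2)^2}a=\frac{2\,(2-(a-2)^2)}a=\frac{2\delta(2\sqrt2-\delta)}a .
\end{equation}
This quantity is at least $\delta$, so $g(\pi/2)\ge\delta/2$.

On $[\theta_1,\pi/2]$, let $\sigma(\theta)=\cos(a(\theta-\theta_2))$, where $\theta_2$ is the midpoint of this interval. There $1/2\le\sigma\le1$, and $(\sigma^2(g/\sigma)')'=\sigma\cdot(g''+a^2g)\le0$. So $g/\sigma$ attains its minimum at an endpoint, and $g\ge\Omega(\delta)$ on the interval.

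We have shown that $g\ge0$ on $[0,\pi/2]$, and that $g\ge c\delta$ there when $|\theta-\theta_0|\ge1/4$, for an absolute constant $0<c\le1$. Define
\[
q(\theta):=q_0(\theta)-\frac{c\delta}2\cos(a(\theta-\theta_0))+2\sin\big(a\max\{0,\ \theta-\pi+\pi/a\}\big).
\]
The last term vanishes on $[0,\pi/2]$, and $\cos(a(\theta-\theta_0))\ge1/2$ when $|\theta-\theta_0|\le1/4$. Hence $u-q\ge c\delta/4$ on $[0,\pi/2]$, which is (1).

The function $\Phi$ is continuous, and it is harmonic away from the rays $\theta=0$, $\theta=\pm(\pi-\pi/a)$ and $\theta=\pi$. For (2), it suffices to check that its angular derivative jumps upward across each ray.
\begin{itemize}
\item At $\pm(\pi-\pi/a)$, the jump is $2ar^a$.
\item At $\pi$, we need $q'(\pi)\le0$. Indeed $q'(\pi)\le a+(a-2)-2a<0$.
\item At $0$, we need $q'(0)\ge0$. We have
\[
q'(0)=a\big(u(\theta_0)-c\delta/2\big)\sin(a\theta_0)+u'(\theta_0)\cos(a\theta_0).
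\]
Both terms are positive, because $a\theta_0\in(\pi/2,\pi)$, $u(\theta_0)>1/2$ and $u'(\theta_0)<0$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Let $\gamma:=\int_0^\infty(1+t)^{-4}t^{a-2}\,dt=\Theta(1)$, and let $\Phi$ be as in Lemma~\ref{lem:minorant}. We claim that for all $z=re^{i\theta}$ with $\re z\ge-1/2$,
\begin{equation}\label{eq:scalar}
\re\big(\bar z\,(z^2F(z))''\big)-a(a+1)\gamma\,\Phi(z)\ge\Omega(\delta)\,r^a-O(1/\delta)\,r^2 .
\end{equation}
For $r\le2$, both $r^a$ and the left side are $O(r^2)$ in absolute value, so \eqref{eq:scalar} holds.

Suppose $r>2$. Extending the integral that defines $F$ down to $t=0$ gives $\gamma z^{a-1}$, by scaling for $z>0$ and then by analytic continuation. Hence
\[
F(z)=\gamma z^{a-1}-\int_0^1(1+t/z)^{-4}t^{a-2}\,dt .
\]
The last integral is holomorphic and bounded on $|z|>3/2$. By Cauchy's estimates, it contributes $O(1)$ to $(z^2F)''$. So the left side of \eqref{eq:scalar} equals
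\[
a(a+1)\gamma\,r^a\big(u(\theta)-q(|\theta|)\big)+O(r).
\]
Since $|\theta|\le\pi/2+O(1/r)$, Lemma~\ref{lem:minorant} bounds this below by $\Omega(\delta)r^a-O(r^{a-1})$. If $r\ge C/\delta$ for a large constant $C$, the first term absorbs the second. Otherwise $r^{a-1}\le r^3\le Cr^2/\delta$. This proves \eqref{eq:scalar}.

Integrating \eqref{eq:scalar} against $\mu$ and using Lemma~\ref{lem:mu}, we get
\[
\Omega(\delta)\|N\|_a^a\le\ip{N}{F(N)}+O(1/\delta)\|N\|_2^2-a(a+1)\gamma\int\Phi\,d\mu .
\]
By Lemma~\ref{lem:compare}, $-\int\Phi\,d\mu\le O(\sum_i|\lambda_i|^a)$, and the theorem follows.
\end{proof}

\begin{remark}\label{rem:limit}
The proof of Lemma~\ref{lem:decor} saves a power of $t$ for every fixed $a\in[3,4)$, and $a=4$ corresponds to the lower bound $n^{1/4}$. The bottleneck is Lemma~\ref{lem:minorant}, which fails for $2+\sqrt2<a\le4$. Indeed, subharmonicity means $q''+a^2q\ge0$ in the sense of distributions. Integrating this against $\sin(a(\theta-\theta_0))$ over $[\theta_0,\pi/2]$ gives $q(\theta_0)+q(\pi/2)\ge0$. But by \eqref{eq:threshold}, $u(\theta_0)+u(\pi/2)<0$ in this range. So a different choice of minorant cannot improve the exponent.
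\end{remark}

\begin{thebibliography}{99}

\bibitem{BBB25} B.~Bals, J.~Blikstad, G.~Bodwin, D.~Dadush, S.~Forster, and Y.~Nazari. Greedy algorithms for shortcut sets and hopsets. arXiv:2511.20111, 2025.

\bibitem{BDH26} B.~Bals, D.~Dadush, G.~Hoppenworth, Y.~Nazari, and R.~Rao K.N. Faster directed hopsets, distance preservers, and deterministic shortcut sets. arXiv:2610.12057, 2026.

\bibitem{BRR10} P.~Berman, S.~Raskhodnikova, and G.~Ruan. Finding sparser directed spanners. In \emph{FSTTCS}, 2010.

\bibitem{BW23} A.~Bernstein and N.~Wein. Closing the gap between directed hopsets and shortcut sets. In \emph{SODA}, 2023.

\bibitem{Bha97} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem{BH23} G.~Bodwin and G.~Hoppenworth. Folklore sampling is optimal for exact hopsets: Confirming the $\sqrt n$ barrier. In \emph{FOCS}, 2023.

\bibitem{BHT23} G.~Bodwin, G.~Hoppenworth, and O.~Trabelsi. Bridge girth: A unifying notion in network design. In \emph{FOCS}, 2023.

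\bibitem{BS26} G.~Bodwin and L.~Samborska. On the communication complexity of shortcut set computation. arXiv:2611.08978, 2026.

\bibitem{Fin18} J.~T. Fineman. Nearly work-efficient parallel algorithm for digraph reachability. In \emph{STOC}, 2018.

\bibitem{HRZ26} B.~Haeupler, A.~Roeyskoe, and Z.~Zhang. Better diameter bounds for efficient shortcuts and a structural criterion for constructiveness. arXiv:2602.10747, 2026.

\bibitem{Hei25} O.~Hein\"avaara. Tracial joint spectral measures. \emph{Inventiones Mathematicae}, 2025. arXiv:2310.03227.

\bibitem{Hes03} W.~Hesse. Directed graphs requiring large numbers of shortcuts. In \emph{SODA}, 2003.

\bibitem{HP18} S.-E. Huang and S.~Pettie. Lower bounds on sparse spanners, emulators, and diameter-reducing shortcuts. In \emph{SWAT}, 2018.

\bibitem{JLS19} A.~Jambulapati, Y.~P. Liu, and A.~Sidford. Parallel reachability in almost linear work and square root depth. In \emph{FOCS}, 2019.

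\bibitem{KP22} S.~Kogan and M.~Parter. New diameter-reducing shortcuts and directed hopsets: Breaking the $O(\sqrt n)$ barrier. In \emph{SODA}, 2022.

\bibitem{Lon26} Z.~Long. Sharp noncommutative Hilbert and Riesz inequalities: classification and spectral corrections. arXiv:2610.10158, 2026.

\bibitem{Pic72} S.~K. Pichorides. On the best values of the constants in the theorems of M.~Riesz, Zygmund and Kolmogorov. \emph{Studia Mathematica}, 44:165--179, 1972.

\bibitem{Ran95} T.~Ransford. \emph{Potential Theory in the Complex Plane}. Cambridge University Press, 1995.

\bibitem{UY91} J.~D. Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM Journal on Computing}, 20(1):100--125, 1991.

\bibitem{VXX24} V.~Vassilevska Williams, Y.~Xu, and Z.~Xu. Simpler and higher lower bounds for shortcut sets. In \emph{SODA}, 2024.

\end{thebibliography}

\end{document}
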